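\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{rema*}{Remarks}
\newtheorem*{nota*}{Notation}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\nov}[1]{\widehat{kG}^{#1}}
\newcommand{\Fib}{\operatorname{Fib}}
\newcommand{\cone}{\operatorname{cone}}

\title{Fibered cones of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
	We show that the characters of a hyperbolic group with vanishing Novikov homology form a disjoint union of open convex cones, each cut out by finitely many elements of the group.
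	This extends to all dimensions, at the level of homology, the description by Thurston and Fried of a fibered cone of a hyperbolic $3$-manifold.
\end{abstract}

%
\section{Introduction}
%

\paragraph{Fibered classes.}
A \emph{character} of a finitely generated group $G$ is a homomorphism $G \to \R$, that is, an element of $H^1(G,\R)$.
A finite subset $\Omega \subset G$ determines the open convex rational polyhedral cone
\begin{equation*}
	\Omega^+ = \left\{ \psi \in H^1(G,\R) \ :\ \psi(g) > 0 \text{ for all } g \in \Omega \right\}.
\end{equation*}
If $G$ is the fundamental group of a closed manifold $M$, every fibration of $M$ over the circle gives a character.
Being fibered is an open condition, so one fibration usually comes with many others.
In dimension three they are organized as follows.

\begin{theo}[Thurston \cite{Thurston}, Fried \cite{Fried}]
\label{res: thurston}
	Let $M$ be a closed oriented hyperbolic $3$-manifold.
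	The fibered classes of $M$ are the integral points of the cones over some open facets of a polytope in $H^1(M,\R)$.
	Each of these cones has the form $\Omega^+$, where $\Omega$ is a finite set of closed orbits of a pseudo-Anosov suspension flow.
\end{theo}

Bieri, Neumann and Strebel \cite{BNS} showed that the union of these cones is an invariant of the fundamental group.
Analogues of Theorem~\ref{res: thurston} have since been found for other groups of small dimension.
Dowdall, Kapovich and Leininger \cite{DKL} developed Fried's theory for free-by-cyclic groups.
Kielak \cite{Kielak} produced a polytope for all free-by-cyclic groups, and also for groups of deficiency one and three-dimensional Poincar\'e duality groups of type $F$ whose group ring embeds in a skew field.

Hyperbolic manifolds and groups also fiber in higher dimensions.
Italiano, Martelli and Migliorini \cite{IMM} constructed fibered cusped hyperbolic $5$-manifolds, and from them a hyperbolic group that maps onto $\Z$ with a non-hyperbolic kernel of type $F$.
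By a theorem of Fisher \cite{Fisher}, there are closed hyperbolic manifolds of every odd dimension whose fundamental group maps onto $\Z$ with a kernel of type $FP(\Q)$.
Battista and Martelli \cite{BM} asked whether the polytopal picture of Theorem~\ref{res: thurston} survives in higher dimensions; the question is repeated in \cite[Section~4]{IMM}.

The low-dimensional proofs use surfaces, train tracks, or the determinant of a single matrix, and none of these is available in general.
Assuming the strong Atiyah conjecture, Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta \cite{JKS} recently built polytopes that compute the $\ell^2$-Betti numbers of kernels in every degree.
To our knowledge, however, it was not known whether a fibered cone of a higher-dimensional hyperbolic group has finitely many sides, or even whether it is convex.

\paragraph{Main results.}
We prove both properties for homological fibering.
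There is no restriction on the dimension, and we assume nothing about the group ring or the finite quotients.
Throughout, $k$ is a non-zero commutative ring.
A \emph{finite complex} over $kG$ is a chain complex of finitely generated free left $kG$-modules that vanishes outside a finite range of non-negative degrees.

\begin{defi}
	Let $\chi$ be a character of $G$.
	The \emph{Novikov ring} $\nov\chi$ consists of the formal sums $\sum a_g g$, with $a_g \in k$, such that for every $t \in \R$ only finitely many $g \in G$ satisfy $a_g \neq 0$ and $\chi(g) \leq t$.
	Given a finite complex $C$, we write $\Sigma(C)$ for the set of characters $\chi$ such that $\nov\chi \otimes_{kG} C$ is acyclic.
\end{defi}

\begin{theo}
\label{res: complexes}
	Let $G$ be a hyperbolic group and $C$ a finite complex over $kG$.
	Every connected component of $\Sigma(C)$ equals $\Omega^+$ for some finite subset $\Omega$ of $G$.
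\end{theo}

The main example is a resolution of the trivial module.
Denote by $\Sigma^\infty(G,k)$ the set of characters $\chi$ such that $H_*(G, \nov\chi) = 0$.
By Sikorav's theorem this is, up to a sign convention, the intersection of the homological invariants $\Sigma^n(G,k)$ of Bieri and Renz; see \cite{BR, Sikorav}, and \cite{Fisher} for general coefficients.
Set
\begin{equation*}
	\Fib(G,k) = \Sigma^\infty(G,k) \cap - \Sigma^\infty(G,k).
\end{equation*}
By the same references, if $G$ is of type $FP_\infty(k)$, then an epimorphism $G \to \Z$ lies in $\Fib(G,k)$ exactly when its kernel is of type $FP_\infty(k)$.

\begin{theo}
\label{res: groups}
	Let $G$ be a hyperbolic group such that the order of every finite subgroup is invertible in $k$.
	Every connected component of $\Sigma^\infty(G,k)$, and every connected component of $\Fib(G,k)$, equals $\Omega^+$ for some non-empty finite subset $\Omega$ of $G$.

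	In particular, the epimorphisms $G \to \Z$ with kernel of type $FP(k)$ are exactly the primitive integral points of a disjoint union of open convex rational polyhedral cones.
\end{theo}

The hypothesis always holds for $k = \Q$, and it holds for $k = \Z$ when $G$ is torsion-free.
The next statement applies for instance to all closed negatively curved manifolds.

\begin{coro}
\label{res: manifolds}
	Let $M$ be a closed aspherical smooth manifold whose fundamental group $G$ is hyperbolic.
	Let $\mathcal U \subset H^1(M,\R)$ be the set of classes of nowhere vanishing closed $1$-forms.
	\begin{enumerate}
		\item Every component of $\mathcal U$ lies in a component $\Omega^+$ of $\Fib(G,\Z)$.
		Hence all primitive integral classes in its convex hull have a kernel of type $FP(\Z)$.
		\item If $\dim M \geq 6$, a primitive integral class in $\Fib(G,\Z)$ is induced by a fibration of $M$ if and only if its kernel is finitely presented.
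	\end{enumerate}
\end{coro}

\begin{rema*}\
	\begin{itemize}
		\item Hyperbolicity is needed, since $\Sigma^\infty(\Z^2,k)$ is a punctured plane.
		It is also necessary to use all homological degrees.
		The Rips construction \cite{Rips} gives a hyperbolic group $G$ that maps onto $\Z^2$ with finitely generated kernel.
		Then $\Sigma^1(G,k)$ contains a punctured plane, so one of its components is not convex.
		\item Our results determine the shape of each homological cone, but they do not answer the question of Battista and Martelli in full.
		We do not prove that the cones are finite in number, or that they lie over the facets of one polytope.
		We do not know whether finite presentability of the kernel is constant on a cone.
		Cusped manifolds are not covered.
	\end{itemize}
\end{rema*}

\paragraph{Strategy.}
An integral character in $\Sigma(C)$ allows us to replace $C$ by the mapping torus of a chain map $f$, which plays the role of the monodromy.
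The character increases linearly along the trajectories of $f$, so these are quasi-geodesics of $G$.
Unlike a pseudo-Anosov map, $f$ is in no way efficient in its homotopy class, and many of its trajectories are superfluous.
We sort them out in three steps.
\begin{enumerate}
	\item Restricting $f$ to a neighborhood of a trajectory gives a product of chain maps taken from a finite list.
	We call the trajectory \emph{essential} if this product is not null-homotopic.
	By Shirshov's height theorem, finitely many periodic essential trajectories control the homology classes of all the others (Lemma~\ref{res: drift}).
	They provide the set $\Omega$.
	\item No homotopy gets rid of an essential periodic trajectory (Proposition~\ref{res: persistence}).
	\item A single homotopy removes, all at once, the trajectories of a high power of $f$ that have many inessential portions (Proposition~\ref{res: removal}).
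	This step uses the finite dimension of the complex.
\end{enumerate}
The duality between a fibered cone and the closed orbits of a flow is Fried's \cite{Fried}.
The local complexes of the first step are an algebraic version of the Conley index \cite{Conley, FR}.
The idea that quasi-geodesic flows in a hyperbolic space behave coarsely like hyperbolic flows appears, in dimension three, in work of Frankel \cite{Frankel}.

%
\section{Localizing the monodromy}
%
\label{sec: monodromy}

\begin{nota*}
	Let $d$ be a word metric on $G$, and let $B$ be a finite complex with a chosen basis in each degree.
	A \emph{cell} is an element $ge$, where $g \in G$ and $e$ is a basis element, and its \emph{position} is $g$.
	Distances between cells, and values of characters on cells, are those of their positions.
	The cells form a $k$-basis of $B$, and a bounded set of cells is finite.

	An \emph{operator} is a $k$-linear map $A \colon B \to B$ that shifts the homological degree by a constant $|A|$.
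	We write $A(x,y)$ for the coefficient of the cell $y$ in $Ax$.
	The \emph{support} of $A$ is the set of pairs $(x,y)$ with $A(x,y) \neq 0$.
	Its \emph{propagation} is the supremum of $d(x,y)$ over the support.
	In this section all operators have finite propagation, which is automatic for $kG$-linear ones.
	We put
	\begin{equation*}
		DA = \partial A - (-1)^{|A|} A \partial,
		\quad \text{so that} \quad
		D(AA') = (DA)A' + (-1)^{|A|} A (DA').
	\end{equation*}
	If $(x,y)$ is in the support of a product $A_n \cdots A_1$, there are cells $x = x_0, x_1, \dots, x_n = y$ with $A_i(x_{i-1},x_i) \neq 0$ for all $i$.
	We call such a sequence an \emph{itinerary} of the product.
	Given a set $\Psi$ of characters, $A$ is \emph{$\Psi$-positive} if $\psi(y) > \psi(x)$ for all $\psi \in \Psi$ and all $(x,y)$ in the support of $A$.
\end{nota*}

For the whole section, $G$ is a hyperbolic group and $\chi \colon G \to \Z$ is an epimorphism with kernel $N$.
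The value of $\chi$ on a group element or a cell is its \emph{level}.
We are given a finite complex $B$, concentrated in degrees $0, \dots, m$, whose differential preserves the level.
We are also given a $kG$-linear chain map $f \colon B \to B$ that raises the level by exactly one.
Our main theorems will be deduced from the next proposition.

\begin{prop}
\label{res: main}
	There is a finite subset $\Omega$ of $G$ such that, for every finite set $\Psi$ of characters, the following are equivalent.
	\begin{enumerate}
		\item $\Psi$ is contained in $\Omega^+$.
		\item There are $n \geq 1$ and a $kG$-linear operator $K$ of degree one such that $f^n + DK$ is $\Psi$-positive.
	\end{enumerate}
\end{prop}

Since $\partial$ preserves the level, in the second condition we can discard all entries of $K$ that do not raise the level by exactly $n$.
We always assume that this has been done.

\paragraph{Ascending paths.}
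An \emph{ascending $\mu$-path} is a finite sequence in $G$ along which the level strictly increases, and whose consecutive terms are at distance at most $\mu$.
Hyperbolicity enters only through the following lemma.

\begin{lemm}
\label{res: fellow}
	For all $\mu \geq 1$ and $s \geq 0$, there are a number $R(\mu,s) \geq s$ and an integer $\tau(\mu,s) \geq 1$ with the following property.
	Consider two ascending $\mu$-paths whose initial points, and whose terminal points, are at distance at most $s$.
	Let $p$ be a term of the first path and $q$ a term of the second, with $\chi(p) = \chi(q)$.
	\begin{enumerate}
		\item We have $d(p,q) \leq R(\mu,s)$.
		\item If $\chi(p)$ differs by at least $\tau(\mu,s)$ from the levels of both endpoints of the first path, then $d(p,q) \leq R(\mu,0)$.
	\end{enumerate}
\end{lemm}

\begin{proof}
	Suppose that geodesic triangles in the Cayley graph are $\delta$-slim and that $\chi$ is $\kappa$-Lipschitz.
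	An ascending $\mu$-path $(p_i)$ satisfies
	\begin{equation*}
		|i-j| \leq |\chi(p_i) - \chi(p_j)| \leq \kappa\, d(p_i,p_j) \leq \kappa\mu |i-j|,
	\end{equation*}
	so it is a quasi-geodesic.
	Hence its Hausdorff distance to a geodesic with the same endpoints is at most a constant $L = L(\mu)$ \cite[Chapter~III.H, Theorem~1.7]{BH}.
	Geodesic quadrilaterals are $2\delta$-slim, so the second path has a term $q'$ with $d(p,q') \leq \Delta$, where $\Delta = 2L + 2\delta + s$.
	If $p$ is at distance more than $L + 2\delta + s$ from both endpoints of its path, we can take $\Delta = 2L + 2\delta$.

	The levels of $q$ and $q'$ differ by at most $\kappa\Delta$.
	Thus $d(q,q') \leq \kappa\mu\Delta$, and $d(p,q) \leq (1 + \kappa\mu)\Delta$.
	We take $R(\mu,s) = (1+\kappa\mu)(2L + 2\delta + s)$, and for $\tau(\mu,s)$ any integer larger than $\kappa(L + 2\delta + s)$.
\end{proof}

Let $\rho \geq 1$ bound the propagations of $\partial$ and $f$.
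We fix the constants
\begin{equation*}
	\lambda = (2m+1)\rho, \qquad
	r = R(\lambda,0), \qquad
	R_0 = R(\lambda, r + \lambda), \qquad
	\sigma = 2\tau(\lambda,R_0).
\end{equation*}
A \emph{track} is an ascending $\lambda$-path whose level increases by exactly one at each step.
We index a track by its levels, $\gamma = (\gamma_a, \dots, \gamma_b)$, and call $b - a$ its \emph{length}.
For example, the positions along an itinerary of $f \cdots f$ form a track.
The group $G$ acts freely on the set of tracks.

\paragraph{Local complexes.}
Given two cells, write $x \succeq y$ if there is a sequence of cells $x = x_0, \dots, x_n = y$, with $n \geq 0$, in which every pair $(x_{i-1},x_i)$ lies in the support of $\partial$ or of $f$.
The \emph{tube} of a track $\gamma = (\gamma_a, \dots, \gamma_b)$ is the set of cells $x$ such that $a \leq \chi(x) \leq b$ and $d(x, \gamma_{\chi(x)}) \leq r$.
Define
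\begin{align*}
	U(\gamma) & = \{ y : x \succeq y \text{ for some $x$ in the tube of } \gamma \}, \\
	V(\gamma) & = \{ x : x \succeq y \text{ for some $y$ in the tube of } \gamma \}.
\end{align*}
Let $E(\gamma) = U(\gamma) \cap V(\gamma)$, and let $E_i(\gamma)$ be the set of its cells of level $i$.

\begin{lemm}
\label{res: local}
	Every cell of $E_i(\gamma)$ is at distance at most $R_0$ from $\gamma_i$.
	If $\gamma'$ is a subtrack of $\gamma$ that contains the levels $i - \sigma$ and $i + \sigma$, then $E_i(\gamma') = E_i(\gamma)$.
\end{lemm}

\begin{proof}
	Let $z \in E_i(\gamma)$.
	Take $x$ and $y$ in the tube with $x \succeq z \succeq y$, and a sequence of cells from $x$ to $y$ through $z$ that witnesses these relations.
	Since $\partial$ lowers the degree, the sequence makes at most $m$ steps within any one level.
	Select one of its cells in each level, choosing $z$ in level $i$.
	The positions of the selected cells form a track whose endpoints are within $r + \lambda$ of the terms of $\gamma$ of the same levels.
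	The first part of Lemma~\ref{res: fellow} gives $d(z,\gamma_i) \leq R_0$.

	Suppose that $\chi(x) < i - \sigma$.
	Apply the second part of Lemma~\ref{res: fellow} to the portions of the two tracks between the levels $\chi(x)$ and $i$.
	It shows that the selected cell of level $i - \sigma/2$ lies in the tube, so we can use this cell in place of $x$.
	We may therefore assume that $\chi(x) \geq i - \sigma$, and likewise that $\chi(y) \leq i + \sigma$.
	Hence $z \in E_i(\gamma')$.
	The other inclusion is clear.
\end{proof}

For an operator $A$, let $A|_\gamma$ be the restriction of its matrix to $E(\gamma) \times E(\gamma)$.
If $x \succeq z \succeq y$ with $x,y \in E(\gamma)$, then $z \in E(\gamma)$.
It follows that $(AA')|_\gamma = A|_\gamma A'|_\gamma$ whenever $A$ and $A'$ are products of copies of $\partial$ and $f$.
So $\partial|_\gamma$ turns the free $k$-module on $E_i(\gamma)$ into a chain complex $B_i(\gamma)$ of finite rank, and $f|_\gamma$ gives chain maps $B_i(\gamma) \to B_{i+1}(\gamma)$.

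\begin{defi}
	The \emph{transfer map} of a track $\gamma = (\gamma_a, \dots, \gamma_b)$ of length more than $2\sigma$ is
	\begin{equation*}
		f^{b - a - 2\sigma}|_\gamma \colon B_{a + \sigma}(\gamma) \to B_{b-\sigma}(\gamma).
	\end{equation*}
	The track is \emph{essential} if this map is not null-homotopic.
\end{defi}

\paragraph{A finite set of periodic tracks.}
Consider the finite directed graph whose vertices are the $G$-orbits of tracks of length $2\sigma$, and whose edges are the $G$-orbits of tracks of length $2\sigma+1$.
An edge goes from its initial subtrack to its terminal subtrack.
Each vertex $v$ carries a complex $B_v$, namely the complex of its middle level.
By Lemma~\ref{res: local}, the transfer map of an edge $e$ from $v$ to $v'$ is a chain map $\theta_e \colon B_v \to B_{v'}$.
We extend it by zero to an endomorphism of $W = \bigoplus_v B_v$.
If $e$ is represented by $(\gamma_{-\sigma}, \dots, \gamma_{\sigma+1})$, we put $g(e) = \gamma_0^{-1}\gamma_1$.

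For a non-empty word $w = e_1 \cdots e_n$ in the edges, set
\begin{equation*}
	\theta_w = \theta_{e_n} \cdots \theta_{e_1}
	\quad \text{and} \quad
	g(w) = g(e_1) \cdots g(e_n).
\end{equation*}
We say that $w$ is \emph{essential} if $\theta_w$ is not null-homotopic.
An essential word is a path in the graph, and its subwords are essential.
Paths $w$ of length $n$ correspond to $G$-orbits of tracks $(\gamma_a, \dots, \gamma_b)$ of length $n + 2\sigma$.
By Lemma~\ref{res: local}, $\theta_w$ is then the transfer map of the track, and $g(w) = \gamma_{a+\sigma}^{-1}\gamma_{b-\sigma}$.

Order the edges, and order the words of a given length lexicographically.
A word is \emph{$q$-decomposable} if it can be written $w' w_1 \cdots w_q w''$ in such a way that every non-trivial permutation of the factors $w_1, \dots, w_q$ gives a strictly smaller word.
We use the combinatorial form of Shirshov's height theorem.

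\begin{theo}[Shirshov \cite{Shirshov}; see {\cite[Chapter~5]{ZSSS}}]
\label{res: shirshov}
	Given a finite ordered alphabet and an integer $q \geq 2$, there is an integer $h$ such that every word that is not $q$-decomposable is a product of at most $h$ powers of words of length at most $q$.
\end{theo}

Let $q = (\operatorname{rank}_k W)^2 + 2$.
Let $\mathcal P$ be the finite set of words of length at most $q$ all of whose positive powers are essential.
The subset of $G$ announced in Proposition~\ref{res: main} is
\begin{equation*}
	\Omega = \{ g(u) : u \in \mathcal P \}.
\end{equation*}

\begin{lemm}
\label{res: drift}
	Let $\psi \in \Omega^+$.
	There are $\epsilon > 0$ and $c \geq 0$ such that every essential track $(\gamma_a, \dots, \gamma_b)$ satisfies
	\begin{equation*}
		\psi(\gamma_b) - \psi(\gamma_a) \geq \epsilon (b-a) - c.
	\end{equation*}
\end{lemm}

\begin{proof}
	It is enough to find $\epsilon$ and $c$ such that $\psi(g(w)) \geq \epsilon |w| - c$ for every essential word $w$, where $|w|$ denotes the length.
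	Both sides are unchanged when the letters of $w$ are permuted.
	So we may assume that $w$ is the smallest of its essential rearrangements.

	The $k$-module $\operatorname{End}_k(W)$ is free of rank less than $q$.
	Hence the alternating multilinear expression
	\begin{equation*}
		\sum_{\pi \in \mathfrak S_q} \operatorname{sign}(\pi)\, A_{\pi(q)} \cdots A_{\pi(1)}
	\end{equation*}
	vanishes on it.
	Thus, for every factorization $w = w' w_1 \cdots w_q w''$, the map $\theta_w$ is a signed sum of the maps attached to the non-trivial permutations of $w_1, \dots, w_q$.
	At least one of the permuted words is therefore essential.
	By minimality, $w$ is not $q$-decomposable.

	Theorem~\ref{res: shirshov} now writes $w$ as a product of at most $h$ powers $u^n$ with $|u| \leq q$.
	These powers are essential.
	If $u \notin \mathcal P$, then $n$ is bounded by a constant that does not depend on $w$.
	The inequality follows, for any $\epsilon > 0$ such that $\psi(g(u)) \geq \epsilon |u|$ for all $u \in \mathcal P$.
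\end{proof}

\paragraph{Essential tracks persist.}
We can now prove one implication of Proposition~\ref{res: main}.

\begin{prop}
\label{res: persistence}
	Let $\psi$ be a character.
	Suppose that $T = f^n + DK$ is $\{\psi\}$-positive, where $n \geq 1$ and $K$ is a $kG$-linear operator of degree one that raises the level by $n$.
	Then $\psi \in \Omega^+$.
\end{prop}

\begin{proof}
	Let $\mu \geq \lambda$ bound the propagations of $T$ and $K$.
	Put $R_1 = R(\mu, R_0 + \rho)$ and $t = 2\tau(\lambda,R_1)$.
	Given an integer $p \geq 1$, let $b = 2t + np$ and
	\begin{equation*}
		P = f^t T^p f^t,
		\qquad
		L = \sum_{i=0}^{p-1} f^t\, T^i K f^{n(p-1-i)} f^t.
	\end{equation*}
	Since $f$ and $T$ are chain maps, we have $P = f^b + DL$.

	Suppose for a contradiction that $\psi(g(u)) \leq 0$ for some $u \in \mathcal P$.
	As $u^2$ is essential, $u$ is a closed path.
	Repeating it gives a bi-infinite periodic sequence $(\gamma_i)_{i \in \Z}$ whose finite portions of length more than $2\sigma$ are essential tracks.
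	Moreover $\psi(\gamma_i) - \psi(\gamma_0)$ is bounded above for $i \geq 0$.
	Let $\gamma = (\gamma_{-\sigma}, \dots, \gamma_{b+\sigma})$.

	We claim that if $L(x,y) \neq 0$, where $x$ has level $0$, $d(x,\gamma_0) \leq R_0 + \rho$ and $d(y,\gamma_b) \leq R_0 + \rho$, then $x \in V(\gamma)$ and $y \in U(\gamma)$.
	Take an itinerary from $x$ to $y$ for one of the summands of $L$.
	Its positions form an ascending $\mu$-path.
	By Lemma~\ref{res: fellow}, each of them is within $R_1$ of the term of $\gamma$ of the same level.
	The first $t$ steps follow $f$, so they form a track.
	By the second part of Lemma~\ref{res: fellow}, the cell of level $t/2$ lies in the tube of $\gamma$.
	Hence $x \in V(\gamma)$.
	The same argument, applied to the last $t$ steps, gives $y \in U(\gamma)$.

	Now let $x \in E_0(\gamma)$ and $y \in E_b(\gamma)$, and expand
	\begin{equation*}
		(DL)(x,y) = \sum_{y'} L(x,y')\, \partial(y',y) + \sum_{x'} \partial(x,x')\, L(x',y).
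	\end{equation*}
	In a non-zero term of the first sum, $y' \in V(\gamma)$ because $y' \succeq y$, and $y' \in U(\gamma)$ by the claim and Lemma~\ref{res: local}.
	Similarly, $x' \in E(\gamma)$ in every non-zero term of the second sum.
	So $L|_\gamma$ is a chain homotopy between the two maps $f^b|_\gamma$ and $P|_\gamma$ from $B_0(\gamma)$ to $B_b(\gamma)$.

	The support of $T$ consists of finitely many $G$-orbits, so $T$ raises $\psi$ by at least some $\epsilon > 0$.
	Hence $P$ raises $\psi$ by at least $\epsilon p - c$, where $c$ does not depend on $p$.
	On the other hand, by Lemma~\ref{res: local}, $\psi(y) - \psi(x)$ is bounded above on $E_0(\gamma) \times E_b(\gamma)$, independently of $p$.
	For large $p$ the map $P|_\gamma \colon B_0(\gamma) \to B_b(\gamma)$ is therefore zero.
	This contradicts the fact that $\gamma$ is essential.
\end{proof}

\paragraph{Patching homotopies.}
For the converse we need to perform many local homotopies at the same time.
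We cut a long range of levels into blocks.
The next lemma lets us choose a homotopy in each block \emph{as a function of the matrix entry being computed}, at the price of losing control in at most $m$ blocks.

Let $\ell, J \geq 1$ be integers and $n = J\ell$.
For $1 \leq j \leq J$, the $j$-th \emph{block} is the range of levels from $(j-1)\ell$ to $j\ell$.
Let $F_j$ be the restriction of $f^\ell$ to level $(j-1)\ell$.
Let $Z$ be the set of pairs of cells $(x,y)$ with $\chi(x) = 0$ and $\chi(y) = n$.
Two pairs $(x,y)$ and $(x',y')$ are \emph{$s$-close} if $d(x,x') \leq s$ and $d(y,y') \leq s$.
Suppose that for every $j$ we are given
\begin{itemize}
	\item a set $I_j$ on which $N$ acts, and an $N$-equivariant map $\alpha_j \colon Z \to I_j$;
	\item an $N$-equivariant family $(K_{j,\nu})_{\nu \in I_j}$ of operators of degree one, from level $(j-1)\ell$ to level $j\ell$, with uniformly bounded propagation.
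\end{itemize}
We write $F_{j,\nu} = F_j + DK_{j,\nu}$.

\begin{lemm}
\label{res: patching}
	There is a $kG$-linear operator $K$ of degree one, raising the level by $n$, with the following property.
	Every $z \in Z$ in the support of $f^n + DK$ is $m\rho$-close to a pair $z_0$ in the support of a product $M_J \cdots M_1$, where
	\begin{enumerate}
		\item for at most $m$ indices $j$, called \emph{singular}, $M_j = K_{j,\nu}$ for some $\nu \in I_j$;
		\item for every other index, $M_j = F_{j,\alpha_j(z_j)}$ for some $z_j \in Z$ that is $m\rho$-close to $z_0$.
	\end{enumerate}
\end{lemm}

\begin{proof}
	Let $\mathcal H_j$ be the complex of operators from level $j\ell$ to level $n$, with differential $D$.
	An element of $\mathcal H_0$ is a function on $Z$.
	Let $e_{j,\nu} \colon \mathcal H_0 \to \mathcal H_0$ be multiplication by the indicator function of $\alpha_j^{-1}(\nu)$, and put
	\begin{equation*}
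		c_{j,\nu} = D e_{j,\nu} - e_{j,\nu} D.
	\end{equation*}
	We have $\sum_\nu e_{j,\nu} = 1$.
	Every pair in the support of $c_{j,\nu}(A)$ is $\rho$-close to a pair in the support of $A$.

	We construct $N$-equivariant chain maps $\Gamma_j \colon \mathcal H_j \to \mathcal H_0$ by induction.
	Let $\Gamma_0$ be the identity, and for $j \geq 1$ set
	\begin{align*}
		\Gamma_j(A) & = \sum_\nu e_{j,\nu} \Gamma_{j-1}(A F_{j,\nu}) + (-1)^{|A|} \sum_\nu c_{j,\nu} \Gamma_{j-1}(A K_{j,\nu}), \\
		\Theta_j(A) & = (-1)^{|A|} \sum_\nu e_{j,\nu} \Gamma_{j-1}(A K_{j,\nu}).
	\end{align*}
	Only finitely many $\nu$ contribute to a given entry.
	By induction, both maps increase the propagation by a bounded amount, so they are well defined.
	Since $\Gamma_{j-1}$ is a chain map, the Leibniz rule gives
	\begin{align*}
		D\Theta_j(A) + \Theta_j(DA)
		& = (-1)^{|A|} \sum_\nu c_{j,\nu} \Gamma_{j-1}(A K_{j,\nu}) + \sum_\nu e_{j,\nu} \Gamma_{j-1}(A\, DK_{j,\nu}) \\
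		& = \Gamma_j(A) - \Gamma_{j-1}(A F_j).
	\end{align*}
	Thus $\Gamma_j$ is a chain map, homotopic to $A \mapsto \Gamma_{j-1}(AF_j)$.
	Apply this identity to the cycle $A = F_J \cdots F_{j+1}$ and sum over $j$.
	We obtain
	\begin{equation*}
		\Gamma_J(1) = F_J \cdots F_1 + DK,
		\quad \text{where} \quad
		K = \sum_{j=1}^J \Theta_j(F_J \cdots F_{j+1}).
	\end{equation*}
	The operator $K$ goes from level $0$ to level $n$ and is $N$-equivariant, so it extends uniquely to a $kG$-linear operator on $B$.

	Unwinding the induction, $\Gamma_J(1)$ is a signed sum of terms $b_J \cdots b_1 (M_J \cdots M_1)$, where each $(b_j,M_j)$ is either $(e_{j,\nu}, F_{j,\nu})$ or $(c_{j,\nu}, K_{j,\nu})$ for some $\nu = \nu_j$.
	Call $j$ singular in the second case.
	The degree of $M_J \cdots M_1$ is the number of singular indices, and an operator of degree more than $m$ is zero.
	So a non-zero term has at most $m$ singular indices.

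	Suppose that such a term does not vanish at $z$.
	Then there are pairs $z = z_J, z_{J-1}, \dots, z_0$ with the following properties.
	The pair $z_0$ lies in the support of $M_J \cdots M_1$.
	If $j$ is singular, $z_{j-1}$ is $\rho$-close to $z_j$.
	Otherwise $z_{j-1} = z_j$ and $\alpha_j(z_j) = \nu_j$.
	In particular all the $z_j$ are $m\rho$-close to $z_0$.
\end{proof}

\paragraph{Removing the inessential tracks.}

\begin{prop}
\label{res: removal}
	Let $\Psi$ be a finite subset of $\Omega^+$.
	There are $n \geq 1$ and a $kG$-linear operator $K$ of degree one such that $f^n + DK$ is $\Psi$-positive.
\end{prop}

\begin{proof}
	Let $\kappa$ be a Lipschitz constant for all the characters in $\Psi$.
	By Lemma~\ref{res: drift}, there is an integer $n_0 > 2\sigma$ such that every $\psi \in \Psi$ increases by at least $1$ along every essential track of length $n_0$.
	Define successively
	\begin{equation*}
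		\mu = 2R_0 + n_0\lambda + \rho, \qquad
		R_2 = R(\mu, 2m\rho), \qquad
		t = 2\tau(\lambda,R_2), \qquad
		\ell = 2t + n_0 \lceil 1 + 2t\kappa\lambda \rceil.
	\end{equation*}
	Finally choose an integer $J > m + m\kappa\mu\ell + 2m\kappa\rho$, and let $n = J\ell$.

	\medskip\noindent\emph{Step 1: the local homotopies.}
	A \emph{gate} is a track $\gamma = (\gamma_{a-t}, \dots, \gamma_{b+t})$ such that $b - a = n_0$ and the middle part $(\gamma_a, \dots, \gamma_b)$ is not essential.
	By Lemma~\ref{res: local}, a gate and its middle part have the same sets $E_i$ for $a + \sigma \leq i \leq b - \sigma$.
	A null-homotopy of the transfer map of the middle part therefore gives an operator $K_\gamma$ of degree one, supported in $E_{a+\sigma}(\gamma) \times E_{b-\sigma}(\gamma)$, such that
	\begin{equation*}
		Q_\gamma = f^{n_0 - 2\sigma} + DK_\gamma
	\end{equation*}
	vanishes on $E_{a+\sigma}(\gamma) \times E_{b-\sigma}(\gamma)$.
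	Here $Q_\gamma$ is regarded as an operator from level $a + \sigma$ to level $b - \sigma$.
	Both $K_\gamma$ and $Q_\gamma$ have propagation at most $\mu$.
	Since $N$ acts freely on gates, we can choose the $K_\gamma$ equivariantly.

	We claim that
	\begin{equation}
	\label{eqn: gate}
		Q_\gamma(x,y) = 0 \quad \text{for all } x \in U(\gamma) \text{ and } y \in V(\gamma).
	\end{equation}
	It suffices to check that such a pair lies in $E(\gamma) \times E(\gamma)$ as soon as it is in the support of $f^{n_0-2\sigma}$, of $\partial K_\gamma$ or of $K_\gamma \partial$.
	In the first case this holds because $x \succeq y$.
	In the second case $x \in E(\gamma)$, and $y' \succeq y$ for some $y' \in E(\gamma)$, so $y \in U(\gamma)$.
	In the third case $y \in E(\gamma)$, and $x \succeq x'$ for some $x' \in E(\gamma)$, so $x \in V(\gamma)$.

	\medskip\noindent\emph{Step 2: patching.}
	Let $I_j$ consist of an $N$-fixed symbol $*$ and of the gates whose levels lie in the $j$-th block.
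	Put $K_{j,*} = 0$.
	For a gate $\gamma \in I_j$, indexed as above, put
	\begin{equation*}
		K_{j,\gamma} = f^{j\ell - b + \sigma}\, K_\gamma\, f^{a + \sigma - (j-1)\ell},
		\quad \text{so that} \quad
		F_{j,\gamma} = f^{j\ell - b + \sigma}\, Q_\gamma\, f^{a + \sigma - (j-1)\ell}.
	\end{equation*}
	Say that a gate is \emph{visible} from $z \in Z$ if it is a subpath of an ascending $\mu$-path whose pair of endpoints is $m\rho$-close to $z$.
	Let $\alpha_j(z)$ be a gate of $I_j$ visible from $z$ if there is one, and $*$ otherwise.
	As $N$ acts freely on $Z$, this choice can be made equivariantly.
	Let $K$ be the operator given by Lemma~\ref{res: patching}.

	\medskip\noindent\emph{Step 3: positivity.}
	Let $z = (x,y) \in Z$ be in the support of $f^n + DK$.
	Take $z_0$, the pairs $z_j$ and the operators $M_j$ as in Lemma~\ref{res: patching}.
	The product $M_J \cdots M_1$ is a product of factors of the form $f$, $Q_\gamma$ or $K_\gamma$.
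	Choose an itinerary $\xi$ of this product whose pair of endpoints is $z_0$.
	Its positions form an ascending $\mu$-path.
	Let $j$ be a non-singular index.

	Suppose that $\alpha_j(z_j)$ is a gate $\gamma = (\gamma_{a-t}, \dots, \gamma_{b+t})$.
	It lies on an ascending $\mu$-path whose pair of endpoints is $2m\rho$-close to $z_0$.
	By Lemma~\ref{res: fellow}, terms of $\xi$ and $\gamma$ of the same level are at distance at most $R_2$.
	The itinerary $\xi$ follows $f$ from level $a - t$ to level $a + \sigma$, and from level $b - \sigma$ to level $b + t$.
	Apply the second part of Lemma~\ref{res: fellow} between the levels $a-t$ and $a$, and between the levels $b$ and $b+t$.
	It shows that the cells of $\xi$ of levels $a - t/2$ and $b + t/2$ lie in the tube of $\gamma$.
	Hence the cell of level $a + \sigma$ is in $U(\gamma)$, and the cell of level $b - \sigma$ is in $V(\gamma)$.
	These two cells form a pair in the support of $Q_\gamma$, which contradicts \eqref{eqn: gate}.

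	So $\alpha_j(z_j) = *$ and $M_j = F_j$.
	In the $j$-th block the positions of $\xi$ thus form a track of length $\ell$.
	This track contains no gate, since such a gate would be visible from $z_j$.
	Remove $t$ steps at each end, and cut the rest into subtracks of length $n_0$.
	All of these subtracks are essential.
	By the choice of $\ell$, every $\psi \in \Psi$ increases by at least $1$ along the $j$-th block of $\xi$.

	Along a singular block, $\psi$ decreases by at most $\kappa\mu\ell$.
	Since $z$ is $m\rho$-close to $z_0$, we conclude that
	\begin{equation*}
		\psi(y) - \psi(x) \geq (J - m) - m\kappa\mu\ell - 2m\kappa\rho > 0.
	\end{equation*}
	Every pair in the support of $f^n + DK$ is a translate of a pair in $Z$, so this operator is $\Psi$-positive.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{res: main}]
	The two implications are Propositions~\ref{res: removal} and~\ref{res: persistence}.
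\end{proof}

%
\section{Applications}
%
\label{sec: applications}

Let $C$ be a finite complex over $kG$.
Two algebraic lemmas, valid for every finitely generated group, reduce the study of $\Sigma(C)$ to Section~\ref{sec: monodromy}.

\paragraph{Compatible characters.}
Let $\Psi$ be a non-empty finite set of characters.
All Novikov rings consist of formal sums, multiplied by the same rule, so
\begin{equation*}
	\Lambda_\Psi = \bigcap_{\psi \in \Psi} \nov\psi
\end{equation*}
is a ring containing $kG$.
We say that $\Psi$ is \emph{compatible} if $\Lambda_\Psi \otimes_{kG} C$ is acyclic.
This depends only on the homotopy type of $C$, and $\{\chi\}$ is compatible exactly when $\chi \in \Sigma(C)$.
We keep the matrix notation of Section~\ref{sec: monodromy} for $\Lambda_\Psi$-linear maps, although their propagation may be infinite.
For a single character, the next lemma is a form of the criterion of Bieri and Renz \cite{BR}.

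\begin{lemm}
\label{res: compatible}
	The set $\Psi$ is compatible if and only if the identity of $C$ is homotopic, over $kG$, to a $\Psi$-positive chain map.
	In particular, compatibility is preserved under passing to non-empty subsets, under rescaling the characters by positive numbers, and under sufficiently small perturbations of the characters.
\end{lemm}

\begin{proof}
	Suppose that $\Phi = 1 - DH$ is $\Psi$-positive.
	Its support consists of finitely many $G$-orbits, so it raises every $\psi \in \Psi$ by at least some $\epsilon > 0$.
	The geometric series shows that $1 - \Phi$ is invertible over $\Lambda_\Psi$.
	This map is also null-homotopic, so $\Lambda_\Psi \otimes C$ is acyclic.

	Conversely, a bounded acyclic complex of free modules is contractible.
	So $1 = Dh$ for some $\Lambda_\Psi$-linear map $h$.
	Let $c$ bound $|\psi(y) - \psi(x)|$ for all $\psi \in \Psi$ and all $(x,y)$ in the support of $\partial$.
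	Let $H$ be obtained from $h$ by keeping only the entries $(x,y)$ such that $\psi(y) - \psi(x) \leq c$ for at least one $\psi \in \Psi$.
	For each $x$ there are finitely many such non-zero entries, so $H$ is defined over $kG$.
	The chain map $1 - DH = D(h - H)$ is $\Psi$-positive.

	The last assertion holds because positivity amounts to finitely many strict linear inequalities on each character.
\end{proof}

\paragraph{Mapping tori.}
The second lemma is a one-sided version of the relation between Novikov homology and finite domination; compare Ranicki \cite{Ranicki}.
The last step of its proof is known as Mather's trick.

\begin{lemm}
\label{res: mapping torus}
	Let $\chi \colon G \to \Z$ be an epimorphism that belongs to $\Sigma(C)$.
	There are a finite complex $B$ whose differential preserves the level, and a $kG$-linear chain map $f \colon B \to B$ that raises the level by one, such that $C$ is homotopy equivalent to $\cone(1-f)$.
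\end{lemm}

\begin{proof}
	Let $N = \ker \chi$.
	After translating the basis of $C$, degree by degree, we may assume that $\partial$ never raises the level.
	It lowers the level by at most some constant $c$.
	The cells of level at most $i$ span a subcomplex $C_{\leq i}$ of free $kN$-modules.

	Let $h$ be a contraction of $\nov\chi \otimes C$.
	Let $\pi \colon \nov\chi \otimes C \to C_{\leq 0}$ be the $kN$-linear map that deletes the cells of positive level.
	On $C_{\leq 0}$, the chain map $p = 1 - D(\pi h)$ is homotopic to the identity.
	Using $1 = \pi(\partial h + h\partial)$ on $C_{\leq 0}$ and $\partial\pi = \pi\partial\pi$, we find
	\begin{equation*}
		p = \pi\partial h - \partial\pi h = \pi\partial(1 - \pi)h.
	\end{equation*}
	So the image of $p$ involves only cells whose level lies between $-c$ and $0$.
	These cells, together with all the cells reached from them by iterating $\partial$ cell by cell, span a subcomplex $Y$ of $C_{\leq 0}$.
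	The levels in $Y$ are bounded, so $Y$ is a finite complex over $kN$.

	Set
	\begin{equation*}
		A = kG \otimes_{kN} C_{\leq 0} \cong \bigoplus_{i \in \Z} C_{\leq i}
		\quad \text{and} \quad
		B = kG \otimes_{kN} Y,
	\end{equation*}
	and take a $kN$-basis of $Y$ as the basis of $B$.
	The inclusion of $Y$ and the map $p$ induce $kG$-linear chain maps $j \colon B \to A$ and $p \colon A \to B$, with $jp \simeq 1$.
	The inclusions $C_{\leq i} \to C_{\leq i+1}$ define a $kG$-linear chain map $\iota \colon A \to A$.
	The differential of $B$ preserves the level, and $f = p\iota j$ raises it by one.

	Since $C$ is the increasing union of the $C_{\leq i}$, the sequence
	\begin{equation*}
		0 \to A \xrightarrow{\ 1 - \iota\ } A \to C \to 0
	\end{equation*}
	is exact.
	All these complexes are bounded and free, so $C \simeq \cone(1 - \iota) \simeq \cone(1 - \iota j p)$.
	Finally, elementary row and column operations transform the endomorphism
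	\begin{equation*}
		\begin{pmatrix} 1 & \iota j \\ p & 1 \end{pmatrix}
	\end{equation*}
	of $A \oplus B$ into $(1 - \iota j p) \oplus 1$, and also into $1 \oplus (1 - p \iota j)$.
	Hence $\cone(1 - \iota j p) \simeq \cone(1-f)$.
\end{proof}

\paragraph{Fibered cones.}
From here on $G$ is hyperbolic.

\begin{prop}
\label{res: cone}
	Let $\chi \colon G \to \Z$ be an epimorphism that belongs to $\Sigma(C)$.
	There is a finite subset $\Omega$ of $G$ such that, for every finite set $\Psi$ of characters, $\{\chi\} \cup \Psi$ is compatible if and only if $\Psi \subset \Omega^+$.
\end{prop}

\begin{proof}
	Take $B$ and $f$ from Lemma~\ref{res: mapping torus}, and $\Omega$ from Proposition~\ref{res: main}.
	Write $\Lambda = \Lambda_{\{\chi\} \cup \Psi}$.
	The set $\{\chi\} \cup \Psi$ is compatible if and only if $1 - f$ is a quasi-isomorphism of $\Lambda \otimes B$, or equivalently a homotopy equivalence.

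	Suppose that $\Psi \subset \Omega^+$.
	By Proposition~\ref{res: main}, some power $f^n$ is homotopic to a $\Psi$-positive chain map $T$ that raises the level by $n$.
	Then $1 - T$ is invertible over $\Lambda$, so
	\begin{equation*}
		1 - f^n = (1-f)(1 + f + \dots + f^{n-1})
	\end{equation*}
	is invertible on the homology of $\Lambda \otimes B$.
	The two factors commute, so $1 - f$ is invertible on homology as well.

	Conversely, suppose that $1 - f$ has a homotopy inverse $u$ over $\Lambda$.
	Over the larger ring $\nov\chi$, the map $1-f$ has the inverse $\sum_{n \geq 0} f^n$.
	Hence
	\begin{equation*}
		u = \sum_{n \geq 0} f^n + DK
	\end{equation*}
	for some $\nov\chi$-linear map $K$.
	Let $u_n$ and $K_n$ be the parts of $u$ and $K$ that raise the level by exactly $n$.
	They are defined over $kG$, and $u_n = f^n + DK_n$ for $n \geq 1$.
	Since $u$ is defined over $\Lambda$, only finitely many $G$-orbits of pairs $(x,y)$ in its support satisfy $\psi(y) \leq \psi(x)$ for some $\psi \in \Psi$.
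	So $u_n$ is $\Psi$-positive for large $n$, and Proposition~\ref{res: main} gives $\Psi \subset \Omega^+$.
\end{proof}

It remains to deduce the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{res: complexes}]
	We may assume that $H^1(G,\R) \neq 0$, since otherwise $\Omega = \emptyset$ works.
	Given $\chi, \psi \in \Sigma(C)$, write $\chi \sim \psi$ if $\{\chi,\psi\}$ is compatible.
	This relation is reflexive and symmetric, and it is open by Lemma~\ref{res: compatible}.

	It is also transitive.
	Suppose that $\psi \sim \chi$ and $\chi \sim \psi'$.
	After perturbing and rescaling $\chi$, we may assume that it is an epimorphism onto $\Z$.
	Let $\Omega$ be given by Proposition~\ref{res: cone}.
	Both $\psi$ and $\psi'$ lie in $\Omega^+$.
	By the same proposition $\{\chi,\psi,\psi'\}$ is compatible, and so $\psi \sim \psi'$.

	The equivalence classes are open and invariant under positive rescaling.
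	Each of them therefore contains an epimorphism onto $\Z$, and so has the form $\Omega^+$ by Proposition~\ref{res: cone}.
	In particular each class is connected.
	The classes partition $\Sigma(C)$ into connected open sets, so they are its connected components.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res: groups}]
	The group $G$ acts cocompactly, with finite stabilizers, on a contractible Rips complex \cite[Chapter~III.$\Gamma$, Theorem~3.21]{BH}.
	By the assumption on $k$, the simplicial chains form a finite resolution $P$ of the trivial module by finitely generated projective $kG$-modules.
	Choose modules $P'_i$ such that $P_i \oplus P'_i$ is finitely generated and free, with $P'_i = 0$ when $P_i = 0$.
	Let $C$ be the direct sum of $P$, of a copy of $P$ shifted up by one degree, and of the contractible complexes $P'_i \to P'_i$ placed in degrees $i+1$ and $i$.
	Then $C$ is a finite complex, and $\Sigma(C) = \Sigma^\infty(G,k)$.

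	By Theorem~\ref{res: complexes}, each component of this set has the form $\Omega^+$.
	The zero character is not in $\Sigma(C)$, because $H_0(C) = k \neq 0$.
	So $\Omega$ is non-empty.

	The set $\Fib(G,k)$ is the disjoint union of the open convex sets
	\begin{equation*}
		\Omega_1^+ \cap - \Omega_2^+ = \left(\Omega_1 \cup \Omega_2^{-1}\right)^+,
	\end{equation*}
	where $\Omega_1^+$ and $\Omega_2^+$ run over the components of $\Sigma^\infty(G,k)$.
	The non-empty ones are its components.
	Finally, every subgroup of $G$ has finite cohomological dimension over $k$, so for such a subgroup type $FP_\infty(k)$ is equivalent to type $FP(k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{res: manifolds}]
	The group $G$ is torsion-free, so Theorem~\ref{res: groups} applies with $k = \Z$.
	Let $\omega$ be a nowhere vanishing closed $1$-form with class $\chi$, and let $X$ be a vector field with $\omega(X) = 1$.
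	On the universal cover, the time-$t$ map of the flow of $X$ raises a primitive of $\omega$ by $t$.
	Fix a triangulation of $M$.
	Simplicial approximation moves points by an amount that is bounded independently of $t$.
	For large $t$ we thus obtain a $\{\chi\}$-positive chain map homotopic to the identity.
	Lemma~\ref{res: compatible} gives $\chi \in \Sigma^\infty(G,\Z)$.
	The same holds for $-\chi$, so $\mathcal U \subset \Fib(G,\Z)$.
	The first assertion now follows from Theorem~\ref{res: groups}.

	For the second assertion, the kernel of a primitive fibered class is the fundamental group of a closed manifold, so it is finitely presented.
	Conversely, suppose that the kernel is finitely presented and of type $FP(\Z)$.
	Then the corresponding infinite cyclic cover of $M$ is finitely dominated \cite{Wall}.
	In dimension at least six, Farrell's theorem \cite{Farrell} says that the class is then induced by a fibration, provided that the Whitehead group of $G$ vanishes; see \cite[Section~1]{KielakSurvey} for this formulation.
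	The Whitehead group of a torsion-free hyperbolic group vanishes by Bartels, L\"uck and Reich \cite{BLR}.
\end{proof}

\end{document}
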